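\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\gl}{\operatorname{GL}}
\newcommand{\spl}{\operatorname{SL}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\res}{\operatorname*{Res}}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gb}{\mathfrak b}
\newcommand{\gp}{\mathfrak p}
\newcommand{\sumst}{\sideset{}{^*}\sum}

\begin{document}

\title{A Bombieri--Vinogradov theorem for cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

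\begin{abstract}
We show that the discriminants of cubic fields up to $X$ are equidistributed
in all admissible reduced residue classes, for almost all moduli up to
$X^{1/2-\epsilon}$. The same holds for the $3$-torsion in class groups of
quadratic fields. These results are deduced from the Lindel\"of hypothesis on
average, in the conductor aspect, for the twists of Shintani's zeta functions
by Dirichlet characters, which we prove unconditionally.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1971 Davenport and Heilbronn \cite{DH} found the density of discriminants
of cubic fields, and the mean size of the $3$-torsion in class groups of
quadratic fields. Their proof rests on the action of $G=\gl_2$ on the space
$V$ of binary cubic forms. Write $P(x)$ for the discriminant of $x\in V$, and
for $D\neq0$ let
\[
h(D):=\sum_{x\in\spl_2(\Z)\backslash V_\Z,\ P(x)=D}|\Stab(x)|^{-1}.
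\]
To a primitive Dirichlet character $\chi$ one attaches the series
\[
\xi_\pm(s,\chi):=\sum_{\pm D>0}h(D)\chi(D)|D|^{-s}.
\]
For trivial $\chi$ these are the zeta functions of Shintani \cite{shintani}.
They satisfy a functional equation of degree four, but they are not Euler
products.

Taniguchi and Thorne \cite{TT}, building on F. Sato \cite{sato} and on
Datskovsky and Wright \cite{DW}, determined the poles of these series through
their theory of orbital $L$-functions. They applied this to the number
$N_3^\pm(X;m,a)$ of cubic fields $K$ with $0<\pm\Disc(K)\leq X$ and
$\Disc(K)\equiv a\bmod m$.

\begin{thm}[Taniguchi--Thorne \cite{scc}]\label{thm:TT}
If $4\nmid m$, there are explicit constants such that
\[
N_3^\pm(X;m,a)=C_1^\pm(m,a)X+K_1^\pm(m,a)X^{5/6}+O(X^{7/9+\epsilon}m^{8/9}).
\]
\end{thm}

This gives equidistribution for $m\leq X^{2/17-\epsilon}$, and their
corresponding theorem on $3$-torsion does so for $m\leq X^{5/43-\epsilon}$.
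Our aim is to reach, on average over $m$, the range $m\leq X^{1/2-\epsilon}$
which the Bombieri--Vinogradov theorem provides for the primes.

\bigskip

There are three main results. Put $C^+=1$ and $C^-=3$. Since an odd
discriminant is $1$ modulo $4$, for $(a,m)=1$ we put
\[
\varepsilon(m,a):=
\begin{cases}
1&4\nmid m,\\
2&4\mid m,\ a\equiv1\bmod4,\\
0&4\mid m,\ a\equiv3\bmod4.
\end{cases}
\]
For a fundamental discriminant $D$, let $h_3(D)$ be the order of the
$3$-torsion subgroup of the class group of $\Q(\sqrt D)$. Let
$M_3^\pm(X;m,a)$ be the sum of $h_3(D)$ over fundamental discriminants with
$0<\pm D\leq X$ and $D\equiv a\bmod m$.

\begin{thm}\label{thm:BV}
Let $1\leq Q\leq X^{1/2}$. Each of the sums
\begin{gather*}
\sum_{m\leq Q}\ \max_{Y\leq X}\ \max_{(a,m)=1}
\biggl|N_3^\pm(Y;m,a)-\frac{C^\pm}{12\zeta(3)}\cdot
\frac{\varepsilon(m,a)Y}{m\prod_{p\mid m}(1-p^{-3})}\biggr|,\\
\sum_{m\leq Q}\ \max_{Y\leq X}\ \max_{(a,m)=1}
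\biggl|M_3^\pm(Y;m,a)-\frac{3+C^\pm}{\pi^2}\cdot
\frac{\varepsilon(m,a)Y}{m\prod_{p\mid m}(1-p^{-2})}\biggr|
\end{gather*}
is $O\bigl(X^{1+\epsilon}(Q^2/X)^{1/128}\bigr)$.
\end{thm}

So a power of $X$ is saved whenever $Q\leq X^\theta$ with $\theta<1/2$. We
have not tried to optimize $1/128$. Each nonzero main term at $Y=X$ is
$\gg X/Q$, so the theorem has a consequence of Linnik type. Given $\eta>0$,
there is $\delta>0$ such that, for all but $O(Q^{1-\delta})$ moduli $m\leq Q$,
every reduced class with $\varepsilon(m,a)\neq0$ contains discriminants of
cubic fields of both signs and of size at most $Q^{2+\eta}$.

The second result is the analytic source of the first. A star on a sum
restricts it to primitive characters.

\begin{thm}[Theorem \ref{thm:meansquare}]\label{thm:lindelof}
For $Q\geq1$ and real $t$,
\[
\sum_{m\leq Q}\ \sumst_{\chi\bmod m}|\xi_\pm(\tfrac12+it,\chi)|^2
\ll \bigl(Q(2+|t|)\bigr)^{2+\epsilon}.
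\]
\end{thm}

In the $Q$ aspect this is what the Lindel\"of bound
$\xi_\pm(\frac12+it,\chi)\ll_t m^\epsilon$ would give, whereas convexity
gives only $Q^{4+\epsilon}$. As the degree is four, it is the counterpart of
the sharp bound for the eighth moment of Dirichlet $L$-functions. It shows
that, once the bias found in \cite[Section 9]{TT} is subtracted, smoothed sums
of $h(D)$ over almost all progressions to prime moduli vary by no more than
about the square root of their size (Corollary \ref{cor:variance}).

The large sieve reduces Theorem \ref{thm:lindelof} to a bound for the mean
square of the coefficients. For Dirichlet $L$-functions this step is trivial.
Here it is the main difficulty, and our third result resolves it.

\begin{thm}\label{thm:moment}
We have $\sum_{|D|\leq X}h_3(D)^2\ll X^{1+\epsilon}$, where $D$ runs over
fundamental discriminants.
\end{thm}

Heath-Brown and Pierce \cite{HBP} proved this with exponent $23/18$. As in
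their work, and in that of Soundararajan \cite{sound} and Heath-Brown
\cite{HB}, we begin with a generator of the cube of an ideal. We then treat
three classes with product $1$ at the same time. An identity
(Lemma \ref{lem:identity}) attaches to them four integers of size $X^{1/4}$,
and a point of a three dimensional lattice lying in a region whose volume is
about the covolume. The remaining device, covering the solutions of a
congruence by few lattices and treating coplanar solutions separately, is a
familiar one in Heath-Brown's work.

\bigskip

Let us mention some related work and the limits of our method. The secondary
term for cubic fields was obtained independently of \cite{scc} by Bhargava,
Shankar and Tsimerman \cite{BST}. Bhargava, Taniguchi and Thorne \cite{BTT}
lowered the exponent $7/9$ to $2/3$, with better dependence on local
conditions, and Ahlquist \cite{ahlquist} has recently gone below $2/3$.
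Progressions were also studied by Belabas and Fouvry \cite{BF}. For the single
class $a=0$ and squarefree moduli, level of distribution $1/2$ is known
\cite{levels,BTT}. That case is special: modulo a prime $p$, the Fourier
transform of the condition $p\mid P(x)$ has typical size $p^{-3}$, which is
smaller than square root cancellation predicts, so one can sum it in absolute
value. For reduced classes we need cancellation in the dual sum.

We do not pass the exponent $1/2$, and Theorem \ref{thm:BV} does not detect
the secondary term. Theorem \ref{thm:lindelof} gains nothing over convexity
in $t$, and Theorem \ref{thm:moment} is only an upper bound.

Section \ref{sec:prelim} collects the facts that we quote on cubic rings and
zeta functions. Theorem \ref{thm:moment} is proved in Section
\ref{sec:triples}, which is elementary. In Section \ref{sec:gauss} we analyze
the Gauss sums in the functional equation, using a theorem of Denef and Gyoja
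\cite{DG} for prime moduli, and obtain a large sieve inequality for them.
Sections \ref{sec:mean} and \ref{sec:AP} contain the proofs of Theorems
\ref{thm:lindelof} and \ref{thm:BV}.

\bigskip
\noindent
{\bf Notation.}
We write $e(z)=\exp(2\pi iz)$. The product of the primes dividing $n$ is
$\rad(n)$, and $(a,n^\infty)$ is the largest divisor of $a$ composed of those
primes. Subscripts denote points over a ring, with $V_N=V_{\Z/N\Z}$ and
$G_N=G_{\Z/N\Z}$. Implied constants may depend on $\epsilon>0$, whose value
may change from line to line. Besides the divisor bound we use the standard
estimates
\begin{equation}\label{eq:rankin}
\#\{d\leq X:\ d\mid n^\infty\}\ll(|n|X)^\epsilon,
\qquad \sum_{n\leq X}\rad(n)^{-1}\ll X^\epsilon .
\end{equation}
Results of \cite{TT} are numbered as in its arXiv version.

\section{Cubic rings and twisted zeta functions}\label{sec:prelim}

We use the conventions of \cite[Section 2]{TT}. The dual space $V^*$ is paired
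with $V$ by $[x,y]=\sum x_iy_i$, and $[x,gy]=[(\det g)g^{-1}x,y]$. The
polynomials
\begin{align*}
P(x)&=x_2^2x_3^2+18x_1x_2x_3x_4-4x_1x_3^3-4x_2^3x_4-27x_1^2x_4^2,\\
P^*(y)&=3y_2^2y_3^2+6y_1y_2y_3y_4-4y_1y_3^3-4y_2^3y_4-y_1^2y_4^2
\end{align*}
are multiplied by $(\det g)^2$ under $g\in G$. There is an equivariant
injection $\iota\colon V_\Z^*\to V_\Z$ with $P\circ\iota=27P^*$, and
stabilizers of nondegenerate points in $\spl_2(\Z)$ have order at most $3$.
Hence at most $3h(27D)$ orbits of $\spl_2(\Z)$ on $V_\Z^*$ have $P^*(y)=D$.
By the Delone--Faddeev correspondence \cite[Theorem 2.1]{TT}, $h(D)$ counts
the cubic rings $R$ of discriminant $D$ with weight
$2/|\operatorname{Aut}R|$.

\begin{lem}\label{lem:rings}
Let $D=D_0f^2$, where $D_0$ is a fundamental discriminant or $1$, and let
$c(f)$ be the largest integer whose cube divides $f$. Then, with $h_3(1)=1$,
\[
h(D)\ll f^\epsilon c(f)h_3(D_0).
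\]
\end{lem}
\begin{proof}
A ring of discriminant $D$ has index $f_2$ in the maximal order of an \'etale
cubic algebra $K$ of discriminant $D_0f_1^2$, where $f=f_1f_2$. By class field
theory there are $O(f_1^\epsilon h_3(D_0))$ such $K$. Indeed, those which are
fields correspond to cubic characters of the ray class group of
$\Q(\sqrt{D_0})$ modulo $f_1$. By \cite[Theorem 6.1]{DW}, the orders in $K$,
counted by index, have generating series
$\zeta_K(s)\zeta(2s)\zeta(3s-1)/\zeta_K(2s)$. Its coefficient at $f_2$ is
$O(f_2^\epsilon c(f_2))$.
\end{proof}

\begin{defn}
Let $\chi$ be primitive modulo $m$. Let $(r,m)=1$, and let $f$ be a
$G_r$-invariant function on $V_r$ with $|f|\leq1$. We put
\begin{align*}
\xi_\pm(s,f,\chi)&:=\sum_{\substack{x\in\spl_2(\Z)\backslash V_\Z\\ \pm P(x)>0}}
\frac{f(x)\chi(P(x))}{|\Stab(x)||P(x)|^s},\\
W_\chi(y)&:=m^{-2}\sum_{x\in V_m}\chi(P(x))e([x,y]/m),\\
\xi^*_\pm(s,f,\chi)&:=\sum_{\substack{y\in\spl_2(\Z)\backslash V^*_\Z\\ \pm P^*(y)>0}}
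\frac{\widehat f(y)W_\chi(y)}{|\Stab(y)||P^*(y)|^s},
\end{align*}
where $\widehat f(y)=r^{-4}\sum_{x\in V_r}f(x)e([x,y]/r)$, so that
$|\widehat f|\leq1$. Without a sign, $\xi$ and $\xi^*$ denote the column
vectors formed by the two series.
\end{defn}

The series converge absolutely for $\Re s>1$. The function
$f\cdot(\chi\circ P)$ on $V_{rm}$ transforms by $\chi^2\circ\det$, and its
Fourier transform is $\chi(r)^4m^{-2}\widehat fW_\chi$. So the following is a
case of the known theory; see \cite[Theorem 4.3, Proposition 8.6 and Section
9]{TT} and \cite{sato,DW}.

\begin{thm}[F. Sato, Datskovsky--Wright, Taniguchi--Thorne]\label{thm:FE}
The function $(s-1)(s-\frac56)\xi(s,f,\chi)$ is entire of finite order. There
is no pole at $s=5/6$ unless $\chi^6$ is principal, and none at $s=1$ unless
$m\in\{1,4\}$. Moreover
\[
\xi(1-s,f,\chi)=\chi(r)^4(rm)^{4s}m^{-2}M(s)\,\xi^*(s,f,\chi),
\]
where
\[
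M(s)=\frac{3^{3s-2}}{2\pi^{4s}}\Gamma(s)^2\Gamma(s-\tfrac16)\Gamma(s+\tfrac16)
\begin{pmatrix}\sin2\pi s&\sin\pi s\\3\sin\pi s&\sin2\pi s\end{pmatrix}.
\]
\end{thm}

For $1/2\leq\Re s\leq3/2$ the matrix $M(s)$ is holomorphic, and its entries
are $O(|s|^{4\Re s-2})$ by Stirling's formula.

We also need some residues at $s=1$. Let $f_p$ be the characteristic function
of the condition $p\mid P(x)$, and put $\delta_p=1-(1-p^{-1})(1-p^{-2})$. Let
$\Phi_p$ be the characteristic function of one of the following conditions on
the ring attached to $x$, the same for all $p$, and define $A_p,B_p$ by the
table.
\[
\begin{array}{cl|c|c}
\hline
&\text{condition at $p$}&1-A_p&1-B_p\\
\hline
\text{(I)}&\text{nonmaximal}&(1-p^{-2})(1-p^{-3})&(1-p^{-2})^2\\
\text{(II)}&\text{nonmaximal or totally ramified}&(1-p^{-2})^2&(1-p^{-2})^2\\
\hline
\end{array}
\]
In both cases $\Phi_p$ is an invariant function on $V_{p^2}$, supported where
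$p^2\mid P(x)$. Extend $f_p,\Phi_p,\delta_p,A_p,B_p$ multiplicatively to
squarefree indices. By \cite[Proposition 8.6, Corollaries 8.14 and 8.15]{TT},
for coprime squarefree $l,d$ we have
\begin{equation}\label{eq:residue}
\res_{s=1}\xi_\pm(s,\Phi_lf_d,{\bf1})=\frac{\pi^2}{36}(C^\pm A_l+3B_l)\delta_d .
\end{equation}
The character of conductor $4$ satisfies $\chi\circ P=1-f_2$. So for this
character and odd $ld$, the residue is \eqref{eq:residue} times $1-\delta_2$.

\section{Triples of ideal classes of order three}\label{sec:triples}

This section proves Theorem \ref{thm:moment}. By Scholz's reflection theorem
\cite{scholz}, the $3$-rank of the class group of a real field $\Q(\sqrt D)$
is at most that of $\Q(\sqrt{-3D})$. So we may assume that $-X\leq D<-4$. In
particular the only units of $F=\Q(\sqrt D)$ are $\pm1$.

\subsection{An identity}
For $z\in\C$ put $I(z)=(z-\bar z)/\sqrt D$. This is an integer if
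$z\in\mathcal O_F$. In each ideal class $c$ of order $3$ choose an integral
ideal $\ga_c$ of least norm, in such a way that $\ga_{c^{-1}}=\bar\ga_c$. It
has norm at most $|D|^{1/2}$, and it is divisible by no rational prime.

By a \emph{triple} we mean classes $(c_1,c_2,c_3)$ of order $3$ which have
product $1$ and generate a group of order $9$. Write $\ga_i=\ga_{c_i}$ and
$H_i=N\ga_i$, and let $H_4$ be the least norm of an integral ideal in the
class $c_1c_2^{-1}$. Choose generators
\[
(\alpha_i)=\ga_i^3\quad(i=1,2,3),\qquad(\alpha_0)=\ga_1\ga_2\ga_3,
\]
with signs such that $\alpha_0^3=\alpha_1\alpha_2\alpha_3$. Throughout,
$\{i,j,k\}=\{1,2,3\}$. The number $\beta_i=\alpha_i\bar\alpha_0/H_i$ generates
the integral ideal $\ga_i^2\bar\ga_j\bar\ga_k$. We attach to the triple the
integers
\[
a_i=I(\alpha_i),\qquad n=I(\alpha_0),\qquad u_i=I(\beta_i),\qquad
\Delta=n^3-a_1a_2a_3 .
\]
Here $a_i\neq0$, since otherwise $\ga_i=\bar\ga_i$ and $c_i^2=1$. The sizes are
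\begin{equation}\label{eq:sizes}
a_i,\,n\ll X^{1/4},\qquad u_i,\,H_i\ll X^{1/2},\qquad\Delta\ll X^{3/4}.
\end{equation}
If $t_i$ is the trace of $\alpha_i$, then
\begin{equation}\label{eq:traces}
\begin{gathered}
t_i^2-Da_i^2=4H_i^3,\qquad t_0^2-Dn^2=4H_1H_2H_3,\\
a_it_0-nt_i=2H_iu_i .
\end{gathered}
\end{equation}

\begin{lem}\label{lem:identity}
We have
\begin{equation}\label{eq:identity}
\Delta H_i=nu_i^2-a_iu_ju_k .
\end{equation}
\end{lem}
\begin{proof}
Take $i=1$. Put $z_\nu=\alpha_\nu/\bar\alpha_\nu$ and $z=z_0$, so that
$z^3=z_1z_2z_3$. After division by $H_1(\bar\alpha_0/\sqrt D)^3$, the
assertion reads
\[
(z-1)^3-\prod_{\nu=1}^3(z_\nu-1)
=\frac{(z-1)(z_1-z)^2}{z_1}-\frac{(z_1-1)(z_2-z)(z_3-z)}{z}.
\]
Substitute $z_2z_3=z^3/z_1$. The terms involving $z_2+z_3$ cancel, and what
remains is $z-1$ times the identity
$(z-1)^2=(z_1-z)^2/z_1+(z_1-1)(z^2/z_1-1)$.
\end{proof}

For example, $D=-4027$ has a triple with $(H_i)=(13,17,29)$,
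$(a_i)=(1,1,-4)$, $n=1$, $(u_i)=(3,8,-7)$ and $\Delta=5$.

\begin{defn}
A triple is \emph{good} if $n\neq0$, $\Delta\neq0$ and
$H_4\geq\min(H_1,H_2,H_3)$. The number of good triples for $D$ is denoted by
$T(D)$.
\end{defn}

Theorem \ref{thm:moment} is an immediate consequence of the next two
propositions.

\begin{prop}\label{prop:many}
We have $h_3(D)^2\ll T(D)+X^\epsilon$.
\end{prop}

\begin{prop}\label{prop:few}
We have $\sum_{-X\leq D<-4}T(D)\ll X^{1+\epsilon}$.
\end{prop}

\subsection{Degenerate triples}

\begin{lem}\label{lem:nzero}
There are $O(h_3(D)^{3/2}X^\epsilon)$ triples for $D$ with $n=0$.
\end{lem}
\begin{proof}
Let $\ga_c'$ be the part of $\ga_c$ composed of split primes. It determines
$c$, since the class of the remaining part has order at most $2$. For a split
prime $p=\gp\bar\gp$ put $e_i=\ord_\gp\ga_i-\ord_{\bar\gp}\ga_i$. If $n=0$,
then $\alpha_0\in\Z$ and $e_1+e_2+e_3=0$. So
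\[
e_1=b_2-b_3,\qquad e_2=b_3-b_1,\qquad e_3=b_1-b_2
\]
with integers $b_i$, which we normalize to have median $0$. Then no two of
them have positive product. Let $\gb_i$ be the product over $p$ of $\gp^{b_i}$
or $\bar\gp^{-b_i}$, according as $b_i\geq0$ or $b_i<0$. We obtain
\[
\ga_1'=\gb_2\bar\gb_3,\qquad\ga_2'=\gb_3\bar\gb_1,\qquad\ga_3'=\gb_1\bar\gb_2 .
\]
Let $A$ be the matrix, indexed by integral ideals, whose $(\gb,\gb')$ entry is
$1$ if $\gb\bar\gb'$ is one of the $\ga_c'$, and $0$ otherwise. It has
$E\ll h_3(D)X^\epsilon$ nonzero entries. The number of triples in question is
at most $\operatorname{tr}A^3$, which is at most the cube $E^{3/2}$ of the
Hilbert--Schmidt norm.
\end{proof}

\begin{lem}\label{lem:elliptic}
Every subgroup of the class group isomorphic to $(\Z/3\Z)^2$ is generated by a
triple which is good or has $n=0$.
\end{lem}
\begin{proof}
Let $c$ have order $3$, and let $(t+a\sqrt D)/2$ generate $\ga_c^3$. Using the
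real cube root, put
\[
R(c)=\bigl(N\ga_c/a^{2/3},\ t/a\bigr).
\]
This is a real point of the elliptic curve $y^2=4x^3+D$. It does not depend on
the sign of the generator, and $R(c^{-1})=-R(c)$. If $R(c)=R(c')$, the two
generators have a rational ratio. Then $\ga_c/\ga_{c'}$ is fixed by
conjugation, and so $c=c'$.

Consider a triple with $n\neq0$ and $\Delta=0$. By \eqref{eq:identity} we have
$nu_i^3=a_iu_1u_2u_3$, so $u_i=\lambda a_i^{1/3}$ for a real $\lambda$
independent of $i$. The last equation of \eqref{eq:traces} now says that the
three distinct points $R(c_i)$ lie on the line $t_0-ny=2\lambda x$. Therefore
$R(c_1)+R(c_2)+R(c_3)=0$.

In the given subgroup, choose $c\neq1$ with $N\ga_c$ least, and a second
generator $b$. The triples
\[
(c,\ bc^\nu,\ (bc^{\nu+1})^{-1}),\qquad\nu=0,1,2,
\]
all satisfy the condition on $H_4$. If the lemma fails, they all have $n\neq0$
and $\Delta=0$. Adding the three relations
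$R(c)+R(bc^\nu)-R(bc^{\nu+1})=0$ gives $3R(c)=0$. A point of order $3$ with
$x\neq0$ has $x^3=-D$, and so $y^2=-3D$. But $y=t/a$ is rational and
$F\neq\Q(\sqrt{-3})$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:many}]
Write $h_3=h_3(D)$. Lemma \ref{lem:elliptic} applies to $(h_3-1)(h_3-3)/48$
subgroups. With Lemma \ref{lem:nzero} this gives
$h_3^2\ll T(D)+h_3^{3/2}X^\epsilon$, and hence
$h_3^2\ll T(D)+X^{4\epsilon}$.
\end{proof}

\subsection{Counting good triples}
We write $u=(u_1,u_2,u_3)$.

\begin{lem}\label{lem:determine}
For a good triple, the following hold.
\begin{enumerate}[{\rm (1)}]
\item The integers $a_1,a_2,a_3,n$ and the vector $u$ determine $D$ and the
triple.
\item Every prime dividing $\gcd(u_1,u_2,u_3)$ divides $\Delta$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By \eqref{eq:identity} the data determine $H_1,H_2,H_3$, and some $u_i$ is
nonzero. By \eqref{eq:traces} they determine both $a_it_0-nt_i\neq0$ and
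\[
a_i^2t_0^2-n^2t_i^2=4a_i^2H_1H_2H_3-4n^2H_i^3 .
\]
So they determine $t_0$, then $D$ and $t_1,t_2,t_3$, and finally
$\alpha_1,\alpha_2,\alpha_3$.

(2) Suppose that $p$ divides each $u_i$ but not $\Delta$. Then $p^2\mid H_i$
for all $i$. Hence $p=\gp\bar\gp$ splits, and each $\ga_i$ is divisible by
exactly one of $\gp,\bar\gp$. We may assume that $\gp$ divides $\ga_1$ and
$\ga_2$. If it also divides $\ga_3$, then
\[
\Delta(\sqrt D)^3\equiv-\bar\alpha_0^3+\bar\alpha_1\bar\alpha_2\bar\alpha_3=0
\mod\gp,
\]
so $p\mid\Delta$. If not, $\beta_3$ is divisible by $\bar\gp$ but not by
$\gp$, so $p\nmid u_3$. Both conclusions are contradictions.
\end{proof}

We now fix nonzero integers $a_1,a_2,a_3,n\ll X^{1/4}$ with $\Delta\neq0$. Let
$\mathcal U$ be the set of vectors $u$ which occur together with them for some
good triple, with $D$ allowed to vary. Put
\[
q=\prod_{p\mid\Delta,\ p\nmid n}p,\qquad
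\rho=|\Delta/n|^{1/2},\qquad
\omega=\frac{(n,\Delta^\infty)}{|n|\rad(\Delta)} .
\]
The next two lemmas use \eqref{eq:identity} at the finite places and at the
infinite place.

\begin{lem}\label{lem:finite}
The set $\mathcal U$ can be divided into $O(X^\epsilon)$ parts with the
following properties. Each part lies in a sublattice of $\Z^3$ of index at
least $\rho^2/\omega$. If $u,u'$ are in the same part, then
$u'\equiv\lambda u\bmod q$ for some $\lambda\in\Z$.
\end{lem}
\begin{proof}
Let $p\mid\Delta$, and put $\mu=\ord_p\Delta$ and $\nu=\ord_pn$. We have
\begin{equation}\label{eq:cong}
nu_i^2\equiv a_iu_ju_k\mod p^\mu .
\end{equation}
Fix the numbers $s_i=\min(\ord_pu_i,\mu)$, and number the indices so that
$s_1\leq s_2\leq s_3$. Put $f=\mu-\nu-2s_2$. We claim that $u$ lies in one of
at most three lattices, each having as index a power of $p$ which is at least
$p^{\mu-\nu+1}$.

Suppose first that $f\geq1$. For $i=1,2$, the left side of \eqref{eq:cong} has
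valuation at most $\mu-f$, and so the right side has the same valuation. It
follows that the three numbers $w_i=u_i/p^{s_i}$ are prime to $p$, and that
$w_1^2/(w_2w_3)$ and $w_2^2/(w_1w_3)$ are determined modulo $p^f$. Then so is
$(w_1/w_2)^3$. This leaves at most three possibilities for the point
$(w_1:w_2:w_3)$ modulo $p^f$. Each defines a lattice whose index has exponent
\[
s_1+s_2+s_3+2f\geq2s_2+f+1=\mu-\nu+1 .
\]

Suppose next that $f\leq0$. We take the lattice $\bigoplus p^{s_i}\Z$, for
which $\sum s_i\geq2s_2\geq\mu-\nu$. We must exclude equality, which means
that $s_1=0$, $s_2=s_3=s$ and $\mu=\nu+2s$. In that case $s<\mu$, so the $s_i$
are the exact valuations. Then \eqref{eq:cong} gives $\ord_pa_1\geq\nu-2s$ and
$\ord_pa_2,\ord_pa_3\geq\nu+s$. Thus $p^{3\nu}$ divides $a_1a_2a_3$ and hence
$\Delta$, which shows that $s\geq\nu$. As $\mu\geq1$, we get $s\geq1$ and
$\nu<\mu$. Now \eqref{eq:cong} with $i=1$ gives $\nu=\ord_pa_1+2s>s$, a
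contradiction. This proves the claim.

Let $\nu=0$, and let $u,u'$ have the same $s_i$ and the same lattice. If
$s_1\geq1$, both vanish modulo $p$. If $s_1=0<s_2$, both are nonzero multiples
of $(1,0,0)$ modulo $p$. If $s_2=0$, then $f\geq1$, and they are unit
multiples of each other modulo $p$ by construction.

We have made at most $3(\mu+1)^3$ choices at $p$. Combining the primes by the
Chinese remainder theorem proves the lemma, because
$\prod_{p\mid\Delta}p^{\mu-\nu+1}=\rho^2/\omega$.
\end{proof}

Divide the parts further according to the value of $g=\gcd(u_1,u_2,u_3)$, and
according to dyadic ranges
\[
U_i\leq|u_i|<2U_i,\qquad K_i\leq H_i<2K_i .
\]
The case $u_i=0$ is counted as a separate range, with $U_i=0$. By Lemma
\ref{lem:determine} (2) and \eqref{eq:rankin}, there are still
$O(X^\epsilon)$ parts. Fix a nonempty part $\mathcal V$, and renumber the
indices so that $U_1^2/K_1\geq U_2^2/K_2\geq U_3^2/K_3$. Then $U_1>0$.

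\begin{lem}\label{lem:infinite}
For $u,u'\in\mathcal V$ and $j=2,3$ we have
$u_j'-u_1'u_j/u_1\ll\rho K_j^{1/2}$.
\end{lem}
\begin{proof}
If $U_2^2\leq4\rho^2K_2$, then $U_j\leq2\rho K_j^{1/2}$ for $j=2,3$, and the
bound is trivial. Otherwise put $\eta=\rho^2K_2/U_2^2<1/4$. By
\eqref{eq:identity}, both
\[
\frac{a_1u_2u_3}{nu_1^2}\qquad\text{and}\qquad\frac{a_2u_1u_3}{nu_2^2}
\]
are within $2\eta$ of $1$. This determines $(u_2/u_1)^3$, and hence $u_2/u_1$
and $u_3/u_1$, up to factors $1+O(\eta)$. So the quantity in the lemma is
$O(\eta U_j)$, and $\eta U_j\leq\eta^{1/2}U_j\leq\rho K_j^{1/2}$.
\end{proof}

\begin{lem}\label{lem:count}
We have $\#\mathcal V\ll1+X\omega$.
\end{lem}
\begin{proof}
Fix $u\in\mathcal V$. By Lemma \ref{lem:infinite}, $\mathcal V$ lies in a
parallelepiped centered at the origin, of volume
$O(U_1\rho^2(K_2K_3)^{1/2})=O(X\rho^2)$. If $\mathcal V$ spans $\R^3$, the
number of lattice points in this body is at most a constant times its volume
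divided by the covolume. By Lemma \ref{lem:finite} this is $O(X\omega)$.

Now suppose that $\mathcal V$ lies in a plane through the origin. We use the
good triple belonging to $u$. Choose complex cube roots $\theta_i$ of
$\alpha_i$ with $\theta_1\theta_2\theta_3=\alpha_0$, and put
\[
\gamma_1=\theta_2\bar\theta_3,\qquad\gamma_2=\theta_3\bar\theta_1,\qquad
\gamma_3=\theta_1\bar\theta_2 .
\]
Then $|\gamma_i|^2=H_jH_k$. Also $\beta_1=\bar\gamma_2\gamma_3$, and similarly
under cyclic permutations. Since $I(\bar zz')$ is a nondegenerate alternating
form on the real plane $\C$, we have $\sum u_i\gamma_i=0$, and the $\gamma_i$
span $\C$ over $\R$ because $u\neq0$. So the map
\[
\psi\colon\R^3\to\C,\qquad\psi(x)=x_1\gamma_1+x_2\gamma_2+x_3\gamma_3
\]
has kernel $\R u$, and $\psi(\mathcal V)$ lies on a line through the origin.

The numbers $\gamma_1/\gamma_3=\beta_2/(H_1H_2)$ and
$\gamma_2/\gamma_3=\bar\beta_1/(H_1H_2)$ generate the ideals
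$\ga_2\bar\ga_3(\ga_1\bar\ga_2)^{-1}$ and
$\ga_3\bar\ga_1(\ga_1\bar\ga_2)^{-1}$. Hence the three $\gamma_i$ belong to
the lattice $\mathcal L=\gamma_3(\ga_1\bar\ga_2)^{-1}$. A nonzero element
$\gamma_3z$ of $\mathcal L$ satisfies
\[
|\gamma_3z|^2=N(z\ga_1\bar\ga_2)\geq H_4,
\]
since $z\ga_1\bar\ga_2$ is an integral ideal in the class $c_1c_2^{-1}$.

Let $u'\in\mathcal V$. By Lemma \ref{lem:finite} we have
$\psi(u')\in q\mathcal L$. By Lemma \ref{lem:infinite},
\[
\psi(u')=\psi\bigl(u'-(u_1'/u_1)u\bigr)\ll\rho(H_1H_2H_3)^{1/2}.
\]
Since the triple is good, $H_1H_2H_3/H_4\leq X$. We conclude that
$\#\psi(\mathcal V)\ll1+X^{1/2}\rho/q$. Here
$\rho=|\Delta n|^{1/2}/|n|\ll X^{1/2}/|n|$ and
$q\geq\rad(\Delta)/(n,\Delta^\infty)$, so this is $O(1+X\omega)$.

Finally, two elements of $\mathcal V$ with the same image differ by an element
of $\R u\cap g\Z^3=\Z u$. Their first coordinates are less than $2|u_1|$ in
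size, so the fibers of $\psi$ on $\mathcal V$ have $O(1)$ elements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:few}]
Given $n$ and $\Delta$, the equation $a_1a_2a_3=n^3-\Delta\neq0$ has
$O(X^\epsilon)$ solutions. By Lemma \ref{lem:determine} (1), Lemma
\ref{lem:count} and \eqref{eq:sizes},
\[
\sum_DT(D)\ll X^\epsilon\sum_{0<|\Delta|\ll X^{3/4}}\ \sum_{0<|n|\ll X^{1/4}}
\left(1+\frac{X\,(n,\Delta^\infty)}{|n|\rad(\Delta)}\right).
\]
By the first estimate in \eqref{eq:rankin},
$\sum_n(n,\Delta^\infty)/|n|\ll X^\epsilon$. The second estimate then shows
that the whole sum is $O(X^{1+\epsilon})$.
\end{proof}

We shall use Theorem \ref{thm:moment} in the following form.

\begin{cor}\label{cor:moment}
We have $\sum_{0<|D|\leq X}h(D)^2\ll X^{1+\epsilon}$. For $L\geq1$, those $D$
which are divisible by $l^2$ for some $l>L$ contribute $O(X^{1+\epsilon}/L)$.
\end{cor}
\begin{proof}
If $l^2\mid D_0f^2$, then $l\mid2f$. By Lemma \ref{lem:rings} and Theorem
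\ref{thm:moment}, the discriminants with $f\geq L/2$ contribute
\[
\ll X^{1+\epsilon}\sum_{L/2\leq f\leq X}\frac{c(f)^2}{f^2}
\leq X^{1+\epsilon}\sum_{c\leq X}c^{-4}\sum_{b\geq L/(2c^3)}b^{-2}
\ll\frac{X^{1+2\epsilon}}{L}.
\]
Taking $L=1$ in this estimate gives the first assertion.
\end{proof}

\section{Gauss sums and the large sieve}\label{sec:gauss}

The classical large sieve \cite[Theorem 7.13]{IK} states that
\begin{equation}\label{eq:LS}
\sum_{m\leq Q}\ \sumst_{\chi\bmod m}\Bigl|\sum_{0<|n|\leq Y}b_n\chi(n)\Bigr|^2
\ll(Q^2+Y)\sum_n|b_n|^2 .
\end{equation}
The goal of this section is a version for the coefficients of the dual series.

\begin{thm}\label{thm:dualLS}
Let $b$ be a function on $\spl_2(\Z)\backslash V_\Z^*$ with $|b|\leq1$. For
$Q,Y\geq1$,
\[
\sum_{m\leq Q}\ \sumst_{\chi\bmod m}
\Bigl|\sum_{0<|P^*(y)|\leq Y}b(y)W_\chi(y)\Bigr|^2\ll(QY)^\epsilon(Q^2+Y)Y,
\]
where $y$ runs over orbits.
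\end{thm}

We begin with three formal properties. If $\chi=\chi_1\chi_2$ with coprime
conductors $m_1,m_2$, the Chinese remainder theorem gives
\begin{equation}\label{eq:mult}
W_\chi=\chi_1(m_2)^4\chi_2(m_1)^4\,W_{\chi_1}W_{\chi_2}.
\end{equation}
A change of variable gives
\begin{equation}\label{eq:equiv}
W_\chi(gy)=\bar\chi(\det g)^2W_\chi(y)\qquad(g\in G_m).
\end{equation}
Lastly, by Parseval's formula, $|W_\chi|^2$ has mean value at most $1$ on
$V_m^*$.

\begin{prop}\label{prop:gauss}
There is an absolute constant $p_0\geq5$ such that the following hold for
$\chi$ primitive modulo $p^k$, $k\geq1$, and $y\in V_\Z^*$.
\begin{enumerate}[{\rm (1)}]
\item If $p\geq p_0$, then
\[
W_\chi(y)=w_\chi\bar\chi(P^*(y))+Z_\chi(y),\qquad|w_\chi|\leq2 .
\]
Here $Z_\chi(y)=0$ unless $k=1$, $\chi^6$ is principal and $p\mid P^*(y)$. In
all cases $|Z_\chi(y)|^2\leq2(P^*(y),p^2)$.
\item If $p<p_0$ and $k\geq10$, put $e_p=\ord_p432$. Then
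\[
W_\chi(y)=\sum_Ow_{\chi,O}\,{\bf1}_O(y)\,\bar\chi(P^*(y)/p^{e_p}),
\qquad w_{\chi,O}\ll1,
\]
where $O$ runs over the finitely many $G_{\Z_p}$-orbits in $V^*_{\Z_p}$ on
which $\ord_pP^*=e_p$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\phi=\operatorname{grad}\log P$. As for any regular prehomogeneous vector
space, $\phi$ and $\operatorname{grad}\log P^*$ are mutually inverse maps
between the open orbits. Every relative invariant is a constant times a power
of $P$, so by comparing degrees we find
\[
P^*(\phi(x))=432/P(x).
\]
The constant is obtained at $x=(1,0,0,1)$. Hence for $p\geq5$, the map $\phi$
is a bijection between the points with unit discriminant, over $\Z_p$ and over
each $\Z/p^j\Z$. Comparing degrees also shows that the Hessian determinants of
$\log P$ and $\log P^*$ are nonzero constant multiples of $P^{-2}$ and
$(P^*)^{-2}$. We take $p_0$ so large that these constants are units for
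$p\geq p_0$.

\smallskip
\emph{The case $k\geq2$.}
Put $j=\lfloor k/2\rfloor$. There is a unit $c$ with
$\chi(1+p^{k-j}z)=e(cz/p^j)$. Summing over the cosets of $p^{k-j}V_{p^k}$, we
see that only those $x$ with $p\nmid P(x)$ and
\begin{equation}\label{eq:stationary}
c\phi(x)+y\equiv0\mod p^j
\end{equation}
contribute to $W_\chi(y)$. For them $P^*(y)\equiv432c^4/P(x)\bmod p^j$.

If $k\geq10$, then $j>e_p$, and $W_\chi$ is supported where $\ord_pP^*=e_p$.
This set is compact and its $G_{\Z_p}$-orbits are open, so they are finite in
number. By \eqref{eq:equiv}, $W_\chi(y)\chi(P^*(y)/p^{e_p})$ is constant on
each orbit $O$. By Parseval's formula, the constant is at most
$\operatorname{vol}(O)^{-1/2}$ in absolute value. This proves (2).

Let $p\geq p_0$. Then $W_\chi(y)=0$ if $p\mid P^*(y)$, so assume
$p\nmid P^*(y)$. We may choose $c$ so that $\chi(z)=e(c\log_p(z)/p^k)$ for all
$z\equiv1\bmod p$, where $\log_p$ is the $p$-adic logarithm. Let
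$x_0\in V_{\Z_p}$ solve $c\phi(x_0)=-y$. Then \eqref{eq:stationary} says that
$x=x_0+p^jz$. Since $3j\geq k$, Taylor expansion gives
\[
W_\chi(y)=p^{-2k}\chi(P(x_0))\,e([x_0,y]/p^k)
\sum_{z\bmod p^{k-j}}e\bigl(c\,\mathcal H(z)/p^{k-2j}\bigr),
\]
where $\mathcal H$ is the quadratic term of $\log P$ at $x_0$. For even $k$
the last sum is constant. For odd $k$ it depends only on the Legendre symbol
of $\det\mathcal H$, which is independent of $x_0$. Moreover $[x_0,y]=-4c$ by
Euler's identity, and $P(x_0)=432c^4/P^*(y)$. Thus
$W_\chi=w_\chi\,\bar\chi\circ P^*$.

\smallskip
\emph{The case $k=1$.}
Denef and Gyoja \cite[Theorems A and C]{DG} prove the following for all
sufficiently large $p$. If $p\nmid P^*(y)$, then $W_\chi(y)$ is the product of
a factor independent of $y$, the value $\bar\chi(P^*(y))$, and the Legendre
symbol of the Hessian determinant of $\log P^*$ at $y$. In our case this
symbol is constant. After enlarging $p_0$, we may therefore define $Z_\chi$ to
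be the restriction of $W_\chi$ to the set $p\mid P^*(y)$.

Identify $V_p^*$ with $V_p$ by $\iota$. By \cite[Lemmas 5.1 and 5.2]{TT}, the
singular set consists of three orbits: zero, the $p(p^2-1)$ forms with a
double root and a simple root, and the $p^2-1$ forms with a triple root. The
determinant maps the stabilizer onto $\mathbb F_p^\times$ for the first two,
and onto the cubes for the third. So \eqref{eq:equiv} shows that $Z_\chi=0$
unless $\chi^6$ is principal. It also shows that $W_\chi(0)=0$ unless $\chi$
is quadratic. For quadratic $\chi$ we again have $W_\chi(0)=0$, because
exactly half of the nonsingular forms have square discriminant
\cite[Lemma 5.2]{TT}. On the other two orbits, Parseval's formula gives
$|W_\chi|^2\leq2p$ and $|W_\chi|^2\leq2p^2$ respectively. A triple root modulo
$p$ forces $p^2\mid P^*(y)$, so the bound for $Z_\chi$ follows.

In both cases $|w_\chi|\leq2$ by Parseval's formula, since at least a quarter
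of all $y$ have $p\nmid P^*(y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dualLS}]
For the finitely many characters modulo $p^k$ with $p<p_0$ and $k<10$, put
$Z_\chi=W_\chi$. Multiply out the local expressions using \eqref{eq:mult}.
This writes $W_\chi(y)$ as a sum of $O(m^\epsilon)$ terms of the form
\[
w\cdot Z_{\chi_0}(y)\,{\bf1}_O(y)\,\bar\chi_1(P^*(y)/d).
\]
Here $\chi=\chi_0\chi_1$ with coprime conductors $m_0,m_1$, and $Z_{\chi_0}$
is the product of the local functions $Z$. The symbol $O$ denotes a choice of
an orbit at each prime $p<p_0$ dividing $m_1$. The number
$d=(432,m_1^\infty)$ is determined by $O$, and $w\ll m^\epsilon$ is
independent of $y$.

Let $m_0'$ be the part of $m_0$ composed of primes $p\geq p_0$. If
$Z_{\chi_0}\neq0$, then $m_0'$ is squarefree, $m_0/m_0'\ll1$, and there are
$O(m_0^\epsilon)$ possibilities for $\chi_0$ given $m_0$. We split the sum
over $y$ further according to $\kappa=(P^*(y),m_0'^2)$. Only multiples
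$\kappa$ of $m_0'$ occur, and $|Z_{\chi_0}(y)|^2\ll m_0^\epsilon\kappa$.

By Cauchy's inequality we may, at the cost of a factor $Q^\epsilon$, estimate
separately the terms with given $\chi_0,O,\kappa$, and then add the results.
Write $P^*(y)=d\kappa n$, and apply \eqref{eq:LS} to the variable $n$ and the
characters $\chi_1$ of conductor at most $Q/m_0$. We obtain the bound
\[
Q^\epsilon\left(\frac{Q^2}{m_0^2}+\frac Y\kappa\right)\kappa
\sum_{\substack{0<|D|\leq Y\\ m_0'\mid D}}h(27D)^2
\leq Q^\epsilon(Q^2+Y)\sum_{\substack{0<|D|\leq Y\\ m_0'\mid D}}h(27D)^2 .
\]
On summing over $m_0$, $\chi_0$, $O$ and $\kappa$, each $D$ is counted
$O((QY)^\epsilon)$ times. Corollary \ref{cor:moment} completes the proof.
\end{proof}

\section{Mean square on the critical line}\label{sec:mean}

We prove Theorem \ref{thm:lindelof} with an additional congruence condition,
as the sieve in Section \ref{sec:AP} requires. Fix a $G_r$-invariant function
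$f$ on $V_r$ with $|f|\leq1$. The implied constants do not depend on $r$ or
$f$.

\begin{thm}\label{thm:meansquare}
With $T=2+|t|$, we have
\[
\sum_{\substack{m\leq Q\\(m,r)=1}}\ \sumst_{\chi\bmod m}
|\xi_\pm(\tfrac12+it,f,\chi)|^2\ll r^{12}(QT)^{2+\epsilon}.
\]
\end{thm}
\begin{proof}
It suffices to treat $Q/2<m\leq Q$. Put $s_0=\frac12+it$, $Y=(QT)^2$ and
\[
J(z)=e^{z^2}\frac{(s_0+z-1)(s_0+z-\frac56)}{(s_0-1)(s_0-\frac56)} .
\]
Then $J(0)=1$, and $J$ decays rapidly in vertical strips, uniformly in $t$. By
Theorem \ref{thm:FE} and the Phragm\'en--Lindel\"of principle, $\xi$ grows
polynomially in vertical strips. Since $J$ cancels its poles, the residue
theorem gives
\begin{align*}
\xi(s_0,f,\chi)={}&\frac1{2\pi i}\int_{(1)}\xi(s_0+z,f,\chi)Y^zJ(z)\frac{dz}z\\
&+\frac1{2\pi i}\int_{(1)}\xi(s_0-z,f,\chi)Y^{-z}J(-z)\frac{dz}z .
\end{align*}
In the second integral apply the functional equation with $s=1-s_0+z$. For
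$0<\sigma=\Re z\leq1$, the factor in front of $\xi^*(s,f,\chi)$ is holomorphic
and satisfies
\[
(rm)^{4s}m^{-2}M(s)Y^{-z}\ll r^6Y^\sigma(1+|z|)^4 .
\]

Expand both Dirichlet series, and cut them into blocks in which $|P|$ or
$|P^*|$ lies in $[Z,2Z)$, with $Z$ a power of $2$. Each block is a finite sum,
so its line of integration may be moved. We take $\sigma=\epsilon$ if
$Z\leq Y$, and $\sigma=1$ otherwise. To the first integral we apply
\eqref{eq:LS} and Corollary \ref{cor:moment}, and to the second Theorem
\ref{thm:dualLS}. By Minkowski's inequality, the $\ell^2$ norm over $\chi$ of
the contribution of one block is
\[
\ll r^6(Y/Z)^\sigma(QZ)^\epsilon(Q^2+Z)^{1/2}.
\]
The sum of this over $Z$ is $O(r^6Y^{1/2+3\epsilon})$, and squaring gives the
theorem.
\end{proof}

A rough bound will be enough for the secondary pole.

\begin{lem}\label{lem:res56}
We have $\res_{s=5/6}\xi_\pm(s,f,\chi)\ll(r^2m)^{1/3+\epsilon}$.
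\end{lem}
\begin{proof}
Proposition \ref{prop:gauss} gives
$W_\chi(y)\ll m^\epsilon(P^*(y),m^2)^{1/2}$. By Cauchy's inequality and
Corollary \ref{cor:moment}, $\xi^*(s,f,\chi)\ll m^{2\epsilon}$ on the line
$\Re s=1+\epsilon$. So the entire function
$e^{s^2}(s-1)(s-\frac56)\xi_\pm(s,f,\chi)$ is $O((r^4m^2)^{1+3\epsilon})$ on
$\Re s=-\epsilon$. It is $O(1)$ on $\Re s=1+\epsilon$. The three lines theorem
at $s=5/6$ gives the result.
\end{proof}

\section{Distribution in arithmetic progressions}\label{sec:AP}

Let $\Phi_p$ be as in case (I) or (II) of Section \ref{sec:prelim}, and fix a
sign. For an $\spl_2(\Z)$-invariant function $f$ on $V_\Z$, write $h(D,f)$ for
the sum defining $h(D)$ with the extra weight $f(x)$. On forms with
$P(x)\neq0$, put
\[
\Psi=\prod_p(1-\Phi_p)=\sum_l\mu(l)\Phi_l .
\]
We also put
\[
\lambda_m=\frac{\pi^2}{36}
\Bigl(C^\pm\prod_{p\nmid m}(1-A_p)+3\prod_{p\nmid m}(1-B_p)\Bigr)
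\prod_{p\mid m}(1-\delta_p).
\]

\begin{thm}\label{thm:general}
For $1\leq Q\leq X^{1/2}$,
\[
\sum_{m\leq Q}\max_{Y\leq X}\max_{(a,m)=1}
\biggl|\sum_{\substack{0<\pm D\leq Y\\D\equiv a\bmod m}}h(D,\Psi)
-\frac{\varepsilon(m,a)\lambda_mY}{\varphi(m)}\biggr|
\ll X^{1+\epsilon}\Bigl(\frac{Q^2}X\Bigr)^{1/128}.
\]
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:BV}]
In case (II), $h(D,\Psi)$ vanishes unless $D$ is $1$ or a fundamental
discriminant. For fundamental $D$, class field theory gives $(h_3(D)-1)/2$
cubic fields, each of weight $2$. There is also the ring
$\Z\times\mathcal O_{\Q(\sqrt D)}$, of weight $1$. So $h(D,\Psi)=h_3(D)$, and
inserting the value of $\lambda_m$ gives the second estimate.

In case (I), the weight is $2$ for a noncyclic cubic field, $2/3$ for a cyclic
one, $1$ for a quadratic field, and $1/3$ for $\Z^3$. Also
\[
\frac{m\lambda_m}{\varphi(m)}
=\frac{C^\pm}{6\zeta(3)}\prod_{p\mid m}(1-p^{-3})^{-1}
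+\frac3{\pi^2}\prod_{p\mid m}(1-p^{-2})^{-1}.
\]
The usual sieve for squarefree numbers shows that the second term accounts for
the quadratic fields in the progression, with error $O(X^{1/2})$. There are
$O(X^{1/2})$ cyclic cubic fields \cite{cohn}. These errors sum to
$O(QX^{1/2})$, and the first estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We may assume $X\geq3$. Put $L=(X^{1/2}/Q)^{1/32}$ and $T=2L^{1/2}$. The bound
to be proved is $X^{1+\epsilon}L^{-1/2}$.

\smallskip
\emph{Smoothing.}
The characteristic function of $[0,1]$ has a smooth minorant and a smooth
majorant $w$ on $[0,\infty)$, equal to $1$ on $[0,1-1/T]$ and to $0$ beyond
$1+1/T$, whose Mellin transforms satisfy
\[
\widetilde w(1)=1+O(1/T),\qquad
\widetilde w(s)\ll|s|^{-1}(1+|s|/T)^{-3}\quad(0<\Re s\leq2).
\]
Since $h(D,\Psi)\geq0$, we may replace the sharp cutoff by $w(|D|/Y)$, and the
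factor $Y$ in the main term by $\widetilde w(1)Y$. The total cost is
$O(X^{1+\epsilon}/T)$.

Let $b(D)$ be supported on $0<\pm D\leq2X$, and put
\[
S(b,\chi)=\sum_Db(D)\chi(D)w(|D|/Y).
\]
Write $b_d$ for the restriction of $b$ to multiples of $d$. By orthogonality
and M\"obius inversion, for $(a,m)=1$,
\begin{equation}\label{eq:orth}
\sum_{D\equiv a\bmod m}b(D)w\Bigl(\frac{|D|}Y\Bigr)
=\frac1{\varphi(m)}\sum_{\substack{kd\mid m\\(k,d)=1}}\mu(d)
\sumst_{\chi\bmod k}\bar\chi(a)S(b_d,\chi).
\end{equation}
When we take absolute values and sum over $m\leq Q$, a pair $(k,d)$ receives
the weight $O(X^\epsilon/(kd))$. We also have
\begin{equation}\label{eq:crude}
\sum_{k\leq Q}\frac1k\sumst_{\chi\bmod k}\max_{Y\leq X}|S(b,\chi)|
\ll X^{1/2+\epsilon}\|b\|_2 .
\end{equation}
To see this, use Mellin inversion on the line $\Re s=1/\log X$, divide $k$
into dyadic ranges, and apply Cauchy's inequality and \eqref{eq:LS}.

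\smallskip
\emph{The terms $l>L$.}
Take $b(D)=\sum_{l>L}\mu(l)h(D,\Phi_l)$. Then $b(D)\ll X^\epsilon h(D)$, and
$b(D)=0$ unless $l^2\mid D$ for some $l>L$. By Corollary \ref{cor:moment},
$\|b_d\|_2\ll X^{1/2+\epsilon}L^{-1/2}$ for every $d$. By \eqref{eq:orth} and
\eqref{eq:crude}, these terms contribute $O(X^{1+\epsilon}L^{-1/2})$.

\smallskip
\emph{The terms $l\leq L$, $d>L^3$.}
If $(l,m)>1$, then $h(D,\Phi_l)$ vanishes on the progression, and we discard
$l$. For each remaining $l\leq L$ we apply \eqref{eq:orth} to
$b(D)=h(D,\Phi_l)$. By Cauchy's inequality, the divisor bound and Corollary
\ref{cor:moment},
\[
\sum_{d>L^3}\frac{\|b_d\|_2}d\ll L^{-3/2}\Bigl(\sum_d\|b_d\|_2^2\Bigr)^{1/2}
\ll L^{-3/2}X^{1/2+\epsilon}.
\]
Using \eqref{eq:crude} and summing over $l$, we again get
$O(X^{1+\epsilon}L^{-1/2})$.

\smallskip
\emph{The terms $l\leq L$, $d\leq L^3$.}
Here $k,d,l$ are pairwise coprime, and $f=\Phi_lf_d$ is an invariant function
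modulo $r=l^2d\leq L^5$. We have
\[
S(b_d,\chi)=\frac1{2\pi i}\int_{(2)}\xi_\pm(s,f,\chi)\widetilde w(s)Y^s\,ds,
\]
and we move the contour to $\Re s=1/2$. By Theorem \ref{thm:meansquare} and
Cauchy's inequality in dyadic ranges,
\[
\sum_{\substack{k\leq Q\\(k,r)=1}}\frac1k\sumst_{\chi\bmod k}
|\xi_\pm(\tfrac12+it,f,\chi)|\ll r^6\bigl(Q(2+|t|)\bigr)^{1+\epsilon}.
\]
Integrating over $t$ and summing over $l$ and $d$, we find that the new
integrals contribute
\[
\ll X^{1/2+\epsilon}QTL^{31}\ll X^{1+\epsilon}L^{-1/2}.
\]

For each $k$, only $O(k^\epsilon)$ characters give a pole at $s=5/6$. By Lemma
\ref{lem:res56}, these poles contribute
\[
\ll X^{5/6+\epsilon}L\,(L^{10}Q)^{1/3}=X^{1+\epsilon}L^{-19/3}.
\]

A pole at $s=1$ occurs only for $k=1$ and, if $4\mid m$, for $k=4$. Fix $m$
and one of these $k$. Multiply the residues given by \eqref{eq:residue} by
$\mu(l)\mu(d)$, and sum over $l\leq L$ prime to $m$ and over divisors
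$d\leq L^3$ of $m$ prime to $k$. Since $A_l,B_l\ll l^{-2+\epsilon}$ and
$\delta_d\ll d^{-1+\epsilon}$, removing the two upper limits costs
$O(X^\epsilon/L)$. The completed sum equals $\lambda_m$ for either value of
$k$. The values $\bar\chi(a)$ for these characters add up to
$\varepsilon(m,a)$. Hence the poles at $s=1$ give
\[
\frac{\varepsilon(m,a)}{\varphi(m)}\bigl(\lambda_m+O(X^\epsilon/L)\bigr)
\widetilde w(1)Y .
\]
This is the main term, and the errors sum to $O(X^{1+\epsilon}/L)$.
\end{proof}

We end by returning to the bias. Let $p\geq5$ be prime, and fix a smooth
function $w$ with compact support in $(0,\infty)$. Put
\[
S(p,a)=\sum_{\pm D>0,\ D\equiv a\bmod p}h(D)w(|D|/X),
\]
and let $S(p)$ be the mean of $S(p,a)$ over $a\in\mathbb F_p^\times$. By
\cite[Theorem 9.1]{TT}, for nonprincipal $\chi$ modulo $p$ the function
$\xi_\pm(s,\chi)$ is entire unless $\chi$ has order $6$, and in that case its
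residue at $5/6$ is known explicitly. The resulting bias is
\[
B(p,a)=\frac{\widetilde w(5/6)X^{5/6}}{p-1}
\sum_{\chi\text{ of order }6}\bar\chi(a)\res_{s=5/6}\xi_\pm(s,\chi).
\]

\begin{cor}\label{cor:variance}
For all $Q,X\geq1$,
\[
\sum_{5\leq p\leq Q}\ \sum_{a\in\mathbb F_p^\times}
|S(p,a)-S(p)-B(p,a)|^2\ll_wQ^{1+\epsilon}X .
\]
\end{cor}
\begin{proof}
By orthogonality and a shift of contour, the inner sum equals
\[
\frac1{p-1}\sumst_{\chi\bmod p}
\biggl|\frac1{2\pi i}\int_{(1/2)}\xi_\pm(s,\chi)\widetilde w(s)X^s\,ds\biggr|^2 .
\]
Now apply Cauchy's inequality to the integral, and Theorem \ref{thm:lindelof}
in dyadic ranges of $p$.
\end{proof}

\end{document}
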